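\documentclass[12pt,reqno]{amsart}
\usepackage{amsthm,amsfonts,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\e}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}

\title[Blow-up for supercritical equations]{Finite-time blow-up for supercritical equations of Benjamin--Ono and Korteweg--de Vries type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct smooth, compactly supported data that blow up in finite time for the dispersion-generalized Benjamin--Ono equation $\partial_tu-\partial_xD^\alpha u+\partial_x(u^2)=0$, for every $\alpha<1/2$ close to $1/2$. We do the same for the generalized Korteweg--de Vries equation $\partial_tu+\partial_x^3u+\partial_x(u^p)=0$, for every integer $p\geq 6$.
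\end{abstract}
\maketitle

\section{Introduction}\label{intro}

The subject of this paper is the initial value problem
\begin{equation}\label{eq}
\begin{cases}
\partial_tu-\partial_xD^\alpha u+\partial_x(u^p)=0;\\
u(0)=\phi,
\end{cases}
\end{equation}
on the line. Here $u$ is real-valued, $D^\alpha$ is the Fourier multiplier $|\xi|^\alpha$, $0<\alpha\leq2$, and $p\geq2$ is an integer. Up to normalization, $(\alpha,p)=(1,2)$ is the Benjamin--Ono equation. The case $\alpha=2$ is the generalized KdV equation. The $L^2$ norm is conserved, and the scale-invariant Sobolev space is $\dot H^{s_c}$, where
\[
a=\frac{\alpha}{p-1},\qquad s_c=\frac12-a .
\]

Ionescu and Kenig \cite{IK} proved that the Benjamin--Ono equation is globally well-posed in $L^2$. Their theorem was extended to $p=2$, $1<\alpha<2$ in \cite{HIKK}; see \cite{MPV} and \cite{MZ} for some $\alpha<1$. For the Benjamin--Ono equation itself one now knows sharp well-posedness \cite{KLV} and, for localized data, soliton resolution \cite{GGM}. Large data are reached in \cite{IK} by rescaling and $L^2$ conservation, which requires $s_c<0$. It has long been expected that global existence actually fails in the supercritical range $s_c>0$. For $p=2$ this range is $\alpha<1/2$, see \cite{LPS} and \cite{KS}. For $\alpha=2$ it is $p>5$, see \cite{BDKM} and \cite{DM}.

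Most of the known blow-up results concern the critical case $s_c=0$: see \cite{Me} and \cite{MM} for $(\alpha,p)=(2,5)$, \cite{KMR} for nearby critical equations, and \cite{MP} for $(\alpha,p)=(1,3)$. In the supercritical range, Koch \cite{Ko} constructed finite-energy self-similar solutions for $\alpha=2$ and the nonlinearity $|u|^{p-1}u$, with $p$ real and slightly larger than $5$. Lan \cite{La} proved stable blow-up for the same equations. Gradient blow-up with bounded amplitude is known for certain negative $\alpha$, see \cite{CCG} and \cite{OP}. To our knowledge, no smooth decaying solution of \eqref{eq} was known to blow up for any $\alpha>0$ when $p=2$, or for any integer $p\geq6$ when $\alpha=2$.

Let $\Lambda=a+y\partial_y$, $T=1/(1+\alpha)$, and $\lambda(t)=(1-t/T)^{1/(1+\alpha)}$. The function $U(x,t)=\lambda^{-a}Q(x/\lambda)$ solves the equation in \eqref{eq} if and only if
\begin{equation}\label{prof}
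\Lambda Q=\partial_y(D^\alpha Q-Q^p).
\end{equation}

\begin{theorem}\label{main}
There is $\delta_*>0$ with the following property. Assume that either

{\rm(i)} $p\in\{2,3,4,5\}$ and $(p-1)/2-\delta_*<\alpha<(p-1)/2$, or

{\rm(ii)} $\alpha=2$ and $p\geq6$.

(a) Equation \eqref{prof} has a real solution $Q\neq0$ that belongs to $\dot H^\rho$ for every $\rho>s_c$.

(b) For any $\sigma\in(s_c,1/2)$ there are $\nu>0$ and a real $\phi\in C_c^\infty(\R)$ such that the solution of \eqref{eq} belongs to $C([0,T):H^\infty)$ and
\[
\big\|\lambda(t)^au(\lambda(t)\,\cdot\,,t)-Q\big\|_{\dot H^\sigma\cap\dot H^3}\leq C\lambda(t)^\nu .
\]
In particular $\|u(t)\|_{L^\infty}\approx(T-t)^{-a/(1+\alpha)}$, and $\|u(t)\|_{H^\sigma}\to\infty$ as $t\to T$.
\end{theorem}

By scaling, the $L^2$ norm of $\phi$ and the blow-up time can be made arbitrarily small. Case (ii) contains every supercritical generalized KdV equation with an integer power. Case (i), with $p=2$, shows that the conjectured threshold $\alpha=1/2$ for global regularity cannot be lowered. With $p=3$ it gives self-similar blow-up for the modified Benjamin--Ono equation as soon as its dispersion is slightly weakened.

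The theorem does not cover all supercritical pairs; for example, it does not cover $\alpha=1$, $p\geq4$. We also do not prove that the blow-up is stable. The implication from (a) to (b), however, is proved for all $\alpha\in(0,2]$ and $p$ with $s_c>0$.

Let us describe the ideas of the proof. Solutions of \eqref{prof} typically oscillate faster and faster as $y\to+\infty$ (cf. \cite{BW}), and the difficulty is to find one that does not. In case (i) we bifurcate from the ground state and determine the rate of concentration by a mass balance, as Koch \cite{Ko} did for $\alpha=2$. The equation is now nonlocal, and in the oscillatory region its linear part does not recover the derivative in the nonlinearity. We work with functions whose Fourier transforms are holomorphic in a sector, in the spirit of complex scaling \cite{AC}. On such functions the linear part behaves like an elliptic operator.

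In case (ii) there is no small parameter. We shoot with the one-parameter family of solutions that do not oscillate at $+\infty$. If none of them were bounded, then zeros could not escape to infinity as the parameter varies. This turns out to be incompatible with the behavior at the two ends of the family.

Finally, $Q$ need not be in $L^2$, so it has to be truncated. We show that the linearized flow is dissipative up to a compact term, and we control the finitely many remaining modes by Brouwer's theorem. This scheme was used for Schr\"odinger equations in \cite{MRRS} and \cite{Li}. A weight of Kato's type \cite{Ka} handles the derivative in the nonlinearity.

Section \ref{sim} introduces the similarity variables. Sections \ref{alg}--\ref{profI} construct the profile in case (i), and sections \ref{ode} and \ref{profII} construct it in case (ii); these two parts are independent. Section \ref{energy} contains the energy estimates, and section \ref{final} completes the proof of Theorem \ref{main}.

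\section{The similarity variables}\label{sim}

We set $\widehat g(\xi)=(2\pi)^{-1}\int e^{-ix\xi}g\,dx$, so that $\widehat{gh}=\widehat g*\widehat h$, and $\jb\xi=(1+|\xi|^2)^{1/2}$. Assume $s_c>0$ and fix $\sigma\in(s_c,1/2)$. For integers $k\geq2$ let $X^k$ be the Hilbert space of real functions with $\widehat g\in L^1_{\rm loc}$ and
\[
\|g\|_{X^k}^2=\|D^\sigma g\|_{L^2}^2+\|\partial^kg\|_{L^2}^2<\infty ,
\]
and let $X^\infty=\bigcap_kX^k$. Since $0<\sigma<1/2$, the elements of $X^k$ have integrable Fourier transforms, so they vanish at infinity. The space $X^k$ is an algebra, $C_c^\infty$ is dense in it, and
\begin{equation}\label{emb}
\|g\|_{L^\infty}+\|g'\|_{H^{k-1}}\lesssim\|g\|_{X^k}\lesssim\|g\|_{H^k}.
\end{equation}
An {\it admissible profile} is a nonzero solution of \eqref{prof} that belongs to $X^\infty$ for every $\sigma\in(s_c,1/2)$.

We use the classical local theory given by the energy method (see \cite{Sa} and \cite{Ka}). For $\phi\in H^\infty$, problem \eqref{eq} has a unique maximal solution in $C([0,T_\phi):H^\infty)$. It depends continuously on $\phi$ on compact time intervals, and it can be continued as long as $\|u\|_{W^{1,\infty}}$ stays bounded.

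Given an admissible profile $Q$, we write
\begin{equation}\label{var}
u(x,t)=\lambda^{-a}\big[Q(y)+\e(y,s)\big],\qquad y=x/\lambda,\quad s=-\log\lambda\in[0,\infty).
\end{equation}
Then \eqref{eq} becomes
\begin{equation}\label{eps}
\partial_s\e=\mathcal L\e-\partial_yN(\e),\qquad \mathcal L\e=\partial_yD^\alpha\e-\Lambda\e-\partial_y(W\e),
\end{equation}
where $W=pQ^{p-1}\in X^\infty$ and $N(\e)=(Q+\e)^p-Q^p-W\e$.

\section{The Banach algebra}\label{alg}

In sections \ref{alg}--\ref{profI} we fix $p\in\{2,3,4,5\}$ and $\alpha_0=(p-1)/2$, and take $\alpha\in[\alpha_0-\delta_0,\alpha_0]$ with $\delta_0$ small. In particular $a\in[1/3,1/2]$. All constants are uniform in $\alpha$.

We use the following result of Frank and Lenzmann \cite{FL}, which is elementary when $\alpha_0=2$. The equation $D^{\alpha_0}R+R=R^p$ has a positive even solution $R\in L^1\cap H^{1+\alpha_0}$ such that, in $L^2$,
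\begin{equation}\label{nondeg}
\ker\big(D^{\alpha_0}+1-pR^{p-1}\big)=\operatorname{span}\{R'\}.
\end{equation}
Since $p$ is an integer, $R\in H^\infty$ and all derivatives of $R^p$ are integrable. Thus $\widehat R$ is continuous and rapidly decreasing.

\begin{lemma}\label{gs}
There are $\theta\in(0,\pi/12]$ and real, even, continuous functions $r=r_\alpha$ with $r_{\alpha_0}=\widehat R$ and $(1+|\xi|^\alpha)r=r^{*p}$, which extend holomorphically to the sector $|\arg\xi|<2\theta$. In this sector $\jb\xi^4r_\alpha$ is bounded and depends continuously on $\alpha$ in the supremum norm. Moreover $r(\xi)\to r(0)$ as $\xi\to0$ along any ray of the sector.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{gs}]
Let $\mathcal C$ be the convolution algebra of even continuous functions $f:\R\to\mathbb C$ with $\sup\jb\xi^4|f|<\infty$. Consider
\[
f=(1+\zeta^\alpha|\xi|^\alpha)^{-1}f^{*p}
\]
near $(f,\zeta,\alpha)=(\widehat R,1,\alpha_0)$, with $\zeta$ complex. The linearization is the identity plus a compact operator, by the Arzel\`a--Ascoli theorem. It is injective by \eqref{nondeg}, because $R'$ is odd. The implicit function theorem gives a locally unique solution $f_{\alpha,\zeta}$, continuous in $(\alpha,\zeta)$ and holomorphic in $\zeta$ in a fixed disc about $1$.

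Let $r=f_{\alpha,1}$. It is real, by uniqueness, and $|r|\lesssim\jb\xi^{-4-\alpha}$. For real $\zeta$ near $1$ the function $\zeta r(\zeta\,\cdot)$ is close to $r$ in $\mathcal C$ and solves the same equation as $f_{\alpha,\zeta}$. Hence $r(\zeta\xi)=\zeta^{-1}f_{\alpha,\zeta}(\xi)$. For $\xi>0$ and complex $\zeta$, this formula gives the extension and the stated properties.
\end{proof}

Let $\Sigma=\{\xi\neq0:|\arg\xi|<\theta\}$. We extend functions from $\Sigma$ to $-\Sigma$ by $q(-\bar\xi)=\overline{q(\xi)}$. Let $w_n(\xi)=|\xi|^{-3/4}\jb\xi^{-n}$, $n\geq2$, and define the real Banach space
\[
\A=\{q\text{ holomorphic in }\Sigma:\ \|q\|:=\sup|q|/w_2<\infty\}.
\]
For $\xi\in\Sigma$ let
\[
(q_1*q_2)(\xi)=\xi\int_\R q_1((1-t)\xi)\,q_2(t\xi)\,dt .
\]
This function is holomorphic, and it is the usual convolution when $\xi>0$. On the real line
\begin{equation}\label{conv}
w_n*w_n\lesssim_n(|\xi|/\jb\xi)^{1/4}\,w_n ,
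\end{equation}
so $\A$ is an algebra. Let
\[
m(\xi)=1+\xi^\alpha,\qquad V=p\,r^{*(p-1)},\qquad g=i\xi r,\qquad \langle q_1,q_2\rangle=\int_\R q_1\overline{q_2}\,d\xi .
\]
Then $mg=V*g$. By Cauchy's estimates, $|\xi^j\partial^jF|\lesssim_j\jb\xi^{-4}$ in $\Sigma$ for $F\in\{r,V,r^{*p}\}$.

\begin{lemma}\label{holder}
If $\|q\|\leq1$ then $|V*q|\lesssim\jb\xi^{-11/4}$. For every $L>1$, the function $V*q$ is H\"older continuous of order $1/2$ on $\Sigma_L=\Sigma\cap\{1/L\leq|\xi|\leq L\}$, with a constant depending only on $L$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{holder}]
The first bound follows from $\jb\xi^{-4}*w_2\lesssim\jb\xi^{-11/4}$. For the second, let $\delta<1/4$ and split the integral defining $V*q$ with a smooth cutoff to $|t-1|\leq\delta$. The part near $t=1$ is $O_L(\delta)$.

In the other part write $\xi q(t\xi)=\partial_t[\widetilde q(t\xi)]$, where $\widetilde q(\xi)=\int_0^\xi q$, and integrate by parts. The result is $\int B(t,\xi)\widetilde q(t\xi)\,dt$, with $|B|+|\partial_\xi B|\lesssim_L\delta^{-1}\jb t^{-4}$. Both $\widetilde q(t\xi)$ and $tq(t\xi)$ are $O_L(1)$, so this part has derivative $O_L(\delta^{-1})$. To compare the values at nearby points $\xi,\xi'$, take $\delta=|\xi-\xi'|^{1/2}$.
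\end{proof}

\section{Linear estimates}\label{lin}

Let $\varphi(\xi)=\xi+\xi^{1+\alpha}/(1+\alpha)$, so that $\varphi'=m$. For $\xi\in\Sigma$ let $\Gamma_\xi$ be the path that leaves $\xi$ in the direction $e^{i\pi/4}$ until $\arg\eta\geq\theta/2$, and then goes radially to infinity. For $0<b\leq1$ and $F\in\A$ define
\begin{equation}\label{K}
K_bF(\xi)=-\frac ib\int_{\Gamma_\xi}\Big(\frac\eta\xi\Big)^{1-a}e^{i(\varphi(\eta)-\varphi(\xi))/b}F(\eta)\,d\eta .
\end{equation}
Parametrize $\Gamma_\xi$ by arclength $\ell$. Then $|\eta|\approx|\xi|+\ell$. The argument of $m(\eta)\,d\eta/d\ell$ lies in $[\theta/2,5\pi/12]$, because $\arg m(\eta)$ is between $0$ and $\alpha\arg\eta$. Since $|m(\eta)|\approx\jb\eta^\alpha$, it follows that
\begin{equation}\label{phase}
\big|e^{i(\varphi(\eta)-\varphi(\xi))/b}\big|\leq e^{-c\jb\xi^\alpha\ell/b}.
\end{equation}
By Cauchy's theorem, $\xi^{1-a}e^{i\varphi/b}K_bF$ is a primitive of $(i/b)\xi^{1-a}e^{i\varphi/b}F$. Thus $q=K_bF$ is holomorphic and
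\begin{equation}\label{Kode}
-b\big(\xi q'+(1-a)q\big)=i\xi(mq-F).
\end{equation}
By symmetry \eqref{Kode} holds on all of $\R\setminus\{0\}$, with $m=1+|\xi|^\alpha$.

\begin{lemma}\label{Kest}
(a) If $|F|\leq w_n$, then $|K_bF|\leq C_n\jb\xi^{-\alpha}w_n$ uniformly in $b$, and $|K_bF|\leq C_b|\xi|^{a-1}$. The operator $K_b:\A\to\A$ is norm continuous in $(\alpha,b)$ for $b>0$.

(b) If $|F|+|\xi F'|\leq\jb\xi^{-3}$, then $\|(K_b-m^{-1})F\|\lesssim b^{3/4}$.

(c) $\sup_{\|q\|\leq1}\|(K_b-m^{-1})(V*q)\|\to0$ as $b\to0$, uniformly in $\alpha$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{Kest}]
The function $|\eta|^{1-a}w_n(\eta)$ decreases with $|\eta|$ and is integrable at $0$. Together with \eqref{phase} this gives both bounds in (a). They show that $|K_bF|/w_2$ is small outside $\Sigma_L$ for large $L$, uniformly for $\|F\|\leq 1$ and $b$ away from $0$. On $\Sigma_L$, continuity in $(\alpha,b)$ follows from dominated convergence.

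Let $G(\eta)=\eta^{1-a}F(\eta)/m(\eta)$ and $e(\eta)=e^{i(\varphi(\eta)-\varphi(\xi))/b}$. Since $e'=(i/b)me$,
\begin{equation}\label{ibp}
\begin{split}
\xi^{1-a}(K_b-m^{-1})F(\xi)&=-\frac ib\int_{\Gamma_\xi}m(\eta)e(\eta)\,[G(\eta)-G(\xi)]\,d\eta\\
&=\int_{\Gamma_\xi}e(\eta)G'(\eta)\,d\eta .
\end{split}
\end{equation}
In (b) we have $|G'|\lesssim|\eta|^{-a}\jb\eta^{-3}\lesssim|\xi|^{1/4-a}\ell^{-1/4}\jb\xi^{-3}$. Integrating against $e^{-c\ell/b}$ gives the claim.

For (c) let $F=V*q$ and consider $|(K_b-m^{-1})F|/w_2$. For $|\xi|\geq L$ it is $O(L^{-\alpha})$, by (a). Since $F$ is bounded, \eqref{K} gives $|K_bF|\lesssim(1+b/|\xi|)^{3/4}$, so the ratio is $O(L^{-3/4}+b^{3/4})$ for $|\xi|\leq1/L$. On $\Sigma_L$ it is $O_L(b^{1/2})$, by Lemma \ref{holder} and the first line of \eqref{ibp}. Let $b\to0$ and then $L\to\infty$.
\end{proof}

\begin{lemma}\label{inv}
If $\delta_0$ is small, then $\mathcal T(v,\mu)=\big(v-m^{-1}(V*v+\mu g),\langle v,g\rangle\big)$ is invertible on $\A\times\R$, with uniformly bounded inverse.
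\end{lemma}

\begin{proof}[Proof of Lemma \ref{inv}]
The operator $\mathcal T$ is norm continuous in $\alpha$, so we may take $\alpha=\alpha_0$. By Lemma \ref{holder} and the Arzel\`a--Ascoli theorem, $\mathcal T$ is the identity plus a compact operator. Suppose that $\mathcal T(v,\mu)=0$. Then $mv=V*v+\mu g\in L^2(\R)$, and pairing with $g$ gives $\mu=0$. By \eqref{nondeg}, $v$ is a multiple of $g$, so $v=0$.
\end{proof}

\section{Self-similar profiles I}\label{profI}

\begin{proposition}\label{P1}
If $\alpha<\alpha_0$ is sufficiently close to $\alpha_0$, then there is an admissible profile.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{P1}]
We first solve
\begin{equation}\label{fix}
q=K_b(q^{*p}+\mu g),\qquad q=r+v,\qquad\langle v,g\rangle=0 .
\end{equation}
With $\mathcal N(v)=(r+v)^{*p}-r^{*p}-V*v$, this reads
\[
\mathcal T(v,\mu)=\big((K_b-m^{-1})(r^{*p}+V*v+\mu g)+K_b\mathcal N(v),\,0\big).
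\]
By Lemmas \ref{Kest} and \ref{inv}, the contraction principle applies in a fixed small ball for all small $b$. The solution is continuous in $(\alpha,b)$ and satisfies
\begin{equation}\label{small}
\|v\|+|\mu|\lesssim b^{3/4}.
\end{equation}
We look for a zero of $\mu(\alpha,b)$, using \eqref{Kode} with $F=q^{*p}+\mu g$.

{\bf Step 1.} Multiply \eqref{Kode} by $r$ and integrate over $\R$. The left-hand side gives
\[
b\int q\,(\xi r'+ar)\,d\xi=b(a-\tfrac12)\langle r,r\rangle+O(b^{7/4}).
\]
The right-hand side gives $-\langle mv-V*v-\mathcal N(v)-\mu g,g\rangle$. Since $mg=V*g$, this equals $\mu\langle g,g\rangle+O(b^{3/2})$. Therefore
\begin{equation}\label{neg}
\mu(\alpha,b)\langle g,g\rangle=b(a-\tfrac12)\langle r,r\rangle+O(b^{3/2}).
\end{equation}

{\bf Step 2.} Take $\alpha=\alpha_0$, so that $a=1/2$. By \eqref{K},
\[
\kappa:=\lim_{\xi\downarrow0}\xi^{1/2}q(\xi)=-\frac ib\int_0^{e^{i\theta/2}\infty}\eta^{1/2}e^{i\varphi(\eta)/b}F(\eta)\,d\eta .
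\]
By \eqref{conv}, Lemma \ref{holder} and \eqref{small}, $|F-mr|\lesssim b^{3/4}+b^{3/2}|\eta|^{-1/2}$. We substitute $\eta=b\zeta$ and let $b\to0$. This gives $b^{-1/2}|\kappa|\to\Gamma(3/2)\widehat R(0)>0$.

Now multiply \eqref{Kode} by $\bar q$, take real parts, and integrate over $\R\setminus\{0\}$. On the left the integrand is $-\frac b2(\xi|q|^2)'$, with integral $b|\kappa|^2$. On the right, $i\xi m|q|^2$ is imaginary. Also $\int\xi\,q^{*p}(\xi)q(-\xi)\,d\xi=0$, as one sees by symmetrizing this absolutely convergent integral on the hyperplane $\xi_1+\dots+\xi_{p+1}=0$. Hence
\[
b|\kappa|^2=\mu\int\xi^2r\operatorname{Re}q\,d\xi=\mu\big(\langle g,g\rangle+O(b^{3/4})\big).
\]
We can therefore fix a small $b_0>0$ with $\mu(\alpha_0,b_0)>0$.

{\bf Step 3.} If $\alpha<\alpha_0$ is close to $\alpha_0$, then $\mu(\alpha,b_0)>0$. By \eqref{neg}, $\mu(\alpha,b)<0$ for very small $b$. Choose $b$ with $\mu(\alpha,b)=0$. Then $q=K_b(q^{*p})$, and $q\neq0$ by \eqref{small}.

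Repeated use of \eqref{conv} and Lemma \ref{Kest} (a) gives $|q|\lesssim_{n}|\xi|^{a-1}\jb\xi^{-n}$ for every $n$. So $q|_\R$ is the Fourier transform of a real function $Q_b$, which is in $X^\infty$ for all $\sigma\in(s_c,1/2)$. Since $\xi q$ is continuous at $0$, \eqref{Kode} holds on $\R$ in the sense of distributions. It states that
\[
b\Lambda Q_b=\partial_y\big(D^\alpha Q_b+Q_b-Q_b^p\big).
\]
With $l=b^{-1/(1+\alpha)}$, the function $Q(y)=l^aQ_b(ly+1/b)$ solves \eqref{prof}.
\end{proof}

\section{A third-order differential equation}\label{ode}

In sections \ref{ode} and \ref{profII} we take $\alpha=2$ and $p\geq6$, so that $a=2/(p-1)<1/2$. In the variable $x=-y$, equation \eqref{prof} is
\begin{equation}\label{o}
Q'''=(x-pQ^{p-1})Q'+aQ .
\end{equation}
For a solution $Q$ let
\begin{equation}\label{ME}
M=Q''+Q^p-xQ,\qquad E=\frac{Q'^2}2+\frac{Q^{p+1}}{p+1}-\frac{xQ^2}2-MQ .
\end{equation}
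Differentiation gives
\begin{equation}\label{ME'}
M'=-(1-a)Q,\qquad E'=(\tfrac12-a)Q^2 .
\end{equation}
Thus $E$ is strictly increasing unless $Q\equiv0$. At a zero of $Q$ we have $E=Q'^2/2$. Solutions are always continued maximally to the right, and are called {\it global} if they exist up to $+\infty$.

Let
\[
h(x)=\frac1{\Gamma(a)}\int_0^\infty s^{a-1}e^{xs-s^3/3}\,ds ,
\]
which solves $h'''=xh'+ah$.

\begin{lemma}\label{family}
(a) There are solutions $Q_A$ of \eqref{o}, depending continuously on $A>0$, such that for $k\geq0$ and $x\leq-CA^{(p-1)/3}$
\begin{equation}\label{left}
\big|\partial_x^k(Q_A-A|x|^{-a})\big|\leq C_k(A+A^p)|x|^{-a-3-k}.
\end{equation}
As $A\to0$, $Q_A/A\to h$ in $C^2$ on compact sets.

(b) If $Q_A$ is global and bounded, then $Q_A(-y)$ is an admissible profile.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{family}]
The function $Q_A(x)=\int_0^\infty e^{xs}f(s)\,ds$ solves \eqref{o} if
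\[
f(s)=\frac A{\Gamma(a)}s^{a-1}e^{-s^3/3}-\int_0^s\Big(\frac\tau s\Big)^{1-a}e^{-(s^3-\tau^3)/3}f^{*p}(\tau)\,d\tau .
\]
In the convolution algebra $L^1(\R_+,e^{-Ls}ds)$ the two terms have norms at most $AL^{-a}$ and $\|f\|^p/L$. If $A^{p-1}L^{-3}$ is small, iteration converges in the ball of radius $2AL^{-a}$. The limit does not depend on $L$ and is continuous in $A$.

Taking $L=|\operatorname{Re}x|$, we see that $Q_A$ is holomorphic in a half-plane $\operatorname{Re}x<-CA^{(p-1)/3}$, where $|Q_A-Ah|\lesssim A^p|\operatorname{Re}x|^{-a-3}$. Also $|h-(-x)^{-a}|\lesssim|\operatorname{Re}x|^{-a-3}$. Part (a) follows from Cauchy's estimates and continuous dependence for differential equations.

For (b) we show by induction that $|Q^{(k)}|\lesssim1/x$ as $x\to+\infty$, for $k\geq1$. The function $Y=Q^{(k)}$ solves $Y''=(x-pQ^{p-1})Y+G$. Here $G$ is a polynomial in $Q,\dots,Q^{(k-1)}$, so it is bounded. For large $x_1$ and $B$, the functions $Z=\pm Y-B/x$ satisfy $Z(x_1)<0$, and $Z''>0$ wherever $Z>0$ and $x\geq x_1$. If $Z$ became positive it would tend to $+\infty$, which is impossible because $Q$ is bounded. This proves the claim.

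Now \eqref{o} gives $(x^aQ)'=O(x^{a-2})$. Together with \eqref{left}, we obtain $Q'\in H^\infty$ and $|Q|+\jb x|Q'|\lesssim\jb x^{-a}$ on $\R$. Hence $\|Q(\cdot+z)-Q\|_{L^2}^2\lesssim\min(z^2,|z|^{1-2a})$, so $Q\in\dot H^\sigma$ for $\sigma\in(s_c,1/2)$.
\end{proof}

\begin{lemma}\label{cont}
(a) If $p$ is odd, or if $Q$ is bounded below, then $Q$ is global.

(b) If $p$ is even, then $Q$ fails to be global if and only if, at some point,
\begin{equation}\label{fall}
Q<0,\quad Q'<0,\quad Q''<0,\quad x-pQ^{p-1}>0 .
\end{equation}
In particular, for every $p$, the set of $A$ for which $Q_A$ is global is closed in $(0,\infty)$.

(c) If $p$ is even and $Q$ is global and negative near $+\infty$, then $Q$ is bounded near $+\infty$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{cont}]
On a bounded interval $[x_0,x_1)$ let $S(x)=1+\sup_{[x_0,x]}|Q|$. By \eqref{ME} and \eqref{ME'},
\[
Q''+Q^p=O(S),\qquad \frac{Q'^2}2+\frac{Q^{p+1}}{p+1}=O(S^2).
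\]
The solution can thus be continued if $S$ is bounded. This is the case under the hypotheses of (a), since then $S^{p+1}\lesssim S^2$. If $S$ is unbounded, then $p$ is even and there are points where $-Q=S-1$ is arbitrarily large. At these points $Q'\leq0$, and the two identities give \eqref{fall}.

Conversely, \eqref{fall} implies $Q'''<0$, so it persists. If $Q$ were global, then $Q\to-\infty$ and $(Q''+Q^p)'=xQ'+aQ<0$ for large $x$. So $Q''\leq C-Q^p$, which forces blow-up.

In (c), $x-pQ^{p-1}>0$ for large $x$. By (b), $Q''\geq0$ wherever $Q'<0$, so $Q'$ stays nonnegative once it is nonnegative. In that case $Q$ is bounded. Otherwise $Q'<0$ for all large $x$. Then $Q'''\leq aQ$ is bounded above by a negative constant, so $Q''$ becomes negative, contradicting (b).
\end{proof}

For fixed $x$ and $M$, the first formula in \eqref{ME} describes an oscillator. The next lemma shows that a solution which is close to the bottom of a deep well never leaves it.

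\begin{lemma}\label{trap}
For every $K\geq1$ there is $n_K$ with the following property. Assume that, at some point $x=x_0$,
\begin{equation}\label{T}
Q>0,\quad Q^{p-1}>n_K,\quad -KQ^{p-1}<x<\tfrac p2Q^{p-1},\quad|Q'|+|Q''|<Q .
\end{equation}
Then $Q$ is global and positive on $[x_0,\infty)$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{trap}]
Constants may depend on $K$. Define $c(x)$ by $c^p-xc=M$, taking the branch with $c=Q(1+O(1/n_K))$ at $x_0$. Let
\[
n=c^{p-1},\qquad P=pn-x,\qquad d=Q-c,\qquad \epsilon=\Big(\frac{Q'^2+Pd^2}{Pc^2}\Big)^{1/2}.
\]
Then $\epsilon(x_0)\lesssim n_K^{-1/2}$. We fix a small $\delta$ and work on the maximal interval on which
\begin{equation}\label{boot}
\epsilon<\delta,\qquad n>n_K/2,\qquad -2Kn<x<\tfrac23pn .
\end{equation}
On this interval $P\approx n$. By \eqref{ME'}, $Pc'=ac-(1-a)d$, so
\begin{equation}\label{slow}
\frac{c'}c=\frac{a+O(\epsilon)}P,\qquad\frac{n'}n=\frac{2+O(\epsilon)}P,\qquad P'=\frac{2pn}P-1+O(\epsilon).
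\end{equation}
Thus $n$ increases at a bounded rate, and $(\frac23pn-x)'\geq\frac13-O(\delta)>0$ when $x\geq0$. Only the first condition in \eqref{boot} can therefore fail.

Let
\[
I_0=E-\Big(\frac{c^{p+1}}{p+1}-\frac{xc^2}2-Mc\Big)=\frac{Q'^2+Pd^2}2+O(nc^2\epsilon^3).
\]
By \eqref{ME'} and the definition of $c$,
\[
I_0'=(\tfrac12-a)Q^2+\tfrac12c^2-(1-a)Qc=(\tfrac12-a)d^2-acd .
\]
Since $Q''=c^p-Q^p+xd$ and $a(p-1)=2$, we also have
\[
\frac{ac}PQ''=-acd-\frac{pn}Pd^2+O(c^2\epsilon^3),\qquad dQ''=-Pd^2+O(nc^2\epsilon^3).
\]
Define
\[
\beta=\frac1P\Big(\frac12-a+\frac{pn}P\Big),\qquad I=I_0-\frac{ac}PQ'+\frac\beta2\,dQ' .
\]
We have $|Q'|\lesssim\epsilon c\sqrt n$, $(c/P)'=O(cn^{-2})$, and $\beta'=O(n^{-2})$. With $\varrho=\epsilon^3+\epsilon n^{-3/2}$, the identities above give
\[
I=\tfrac12Pc^2\big(\epsilon^2+O(\varrho)\big),\qquad I'=\tfrac12\beta Pc^2\epsilon^2+O(c^2\varrho).
\]
Let $\omega=c^2\sqrt{Pn}$. By \eqref{slow}, $\omega'/\omega=\beta+(3a+O(\epsilon))/P$. Hence
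\[
\Big(\frac I\omega\Big)'=\frac{c^2}\omega\Big(-\frac{3a}2\epsilon^2+O(\varrho)\Big).
\]
Take $\delta$ small and then $n_K$ large. Wherever $n_K^{-1/2}\leq\epsilon\leq\delta$, the quantity $I/\omega$ is decreasing and comparable to $\epsilon^2$. So $\epsilon\lesssim n_K^{-1/2}$ throughout. Consequently \eqref{boot} holds for all $x\geq x_0$, and $Q=c(1+O(\epsilon))>0$.
\end{proof}

\begin{lemma}\label{pos}
Assume that $x_1\geq1$, $Q>0$ on $[x_1,x_2)$, and $|Q|+|Q'|+|Q''|\leq B$ at $x_1$.

(a) There is $X_0=X_0(x_1,B)>x_1$ such that \eqref{T} holds, with $K=1$, at every $x\in[X_0,x_2)$ at which $Q'=Q''=0$.

(b) If $x_2=\infty$ and $Q'\geq0$ near $+\infty$, then \eqref{T} holds, with $K=1$, at arbitrarily large points.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{pos}]
Let $z_*=(3/p)^{1/(p-1)}$ and $C_*=3z_*-z_*^p$. By Young's inequality, $Q^p\geq3xQ-C_*x^{1+a/2}$, so $2xQ\leq M-Q''+C_*x^{1+a/2}$. With $k=(1-a)/2$, \eqref{ME'} gives
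\[
-(x^kM)'\leq kC_*x^{1/2}-kx^{k-1}Q'' .
\]
Moreover,
\[
x^{k-1}Q''=\big(x^{k-1}Q'+(1-k)x^{k-2}Q\big)'+(1-k)(2-k)x^{k-3}Q .
\]
We integrate, using $Q>0$ and $2kC_*/3=z_*-z_*^p$. At every point where $Q'\geq0$ we get
\begin{equation}\label{jensen}
-M\leq(z_*-z_*^p)\,x^{1+a/2}+C(x_1,B).
\end{equation}

For (a), let $z=x^{-a/2}Q(x)$. Since $Q''(x)=0$, \eqref{jensen} gives $z-z^p\leq z_*-z_*^p+O(1/x)$. The function $z-z^p$ is strictly concave and is maximal where $pz^{p-1}=1$, whereas $pz_*^{p-1}=3$. So, for large $x$, either $pQ^{p-1}>2x$ or $pQ^{p-1}\leq(1-\delta_p)x$, where $\delta_p>0$ depends only on $p$. In the first case \eqref{T} holds.

In the second case let $s_1=(6/a)^{1/3}$ and $f(s)=Q(x-s)$ for $0\leq s\leq2s_1$. We may assume $\delta_px>2s_1$ and $x-2s_1>x_1$, so $f>0$. We have $f'(0)=f''(0)=0$ and
\[
f'''=(x-s-pf^{p-1})f'-af .
\]
The coefficient of $f'$ is positive as long as $f\leq f(0)$. Hence $f$ is decreasing and concave, and $f'''\leq-af$. This inequality forces $f(s_1)\leq f(0)/2$. By concavity $f(2s_1)\leq0$, a contradiction.

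For (b), \eqref{jensen} and \eqref{ME'} show that $\int_x^{2x}Q\lesssim x^{1+a/2}$. Since $Q$ is nondecreasing, $Q\lesssim x^{a/2}$. Thus, given $\eta>0$, there are arbitrarily large $x_3$ with $Q'(x_3)<\eta$. The function $Q'(x)+\eta(x-x_3)^2$ has an interior minimum on $[x_3-1,x_3+1]$, at which $|Q'|+|Q''|\leq3\eta$.

Since $(Q''+Q^p-axQ)'=(1-a)xQ'\geq0$ and $Q$ is bounded away from $0$, we have $Q^{p-1}\geq ax-C$ at these points. As $ap>2$, condition \eqref{T} follows.
\end{proof}

\begin{lemma}\label{sign}
If $Q$ is global, positive on $[x_1,\infty)$, and unbounded there, then either $M<0$ for all large $x$, or $E>0$ for all large $x$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{sign}]
Otherwise, by \eqref{ME'}, $0\leq M\leq C$ and $E\leq0$ on $[x_1,\infty)$. Then \eqref{ME} and \eqref{ME'} give
\begin{equation}\label{tail}
Q'^2\leq xQ^2+CQ,\qquad(\tfrac12-a)\int_x^\infty Q^2\leq-E\leq\tfrac12xQ^2+CQ .
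\end{equation}
Call a large integer $j$ {\it high} if $Q\geq1$ somewhere in $[j,j+1]$. In that case the first bound implies $\int_j^{j+2}Q^2\gtrsim j^{-1/2}$.

Since $Q$ is unbounded and square integrable, there are arbitrarily large $j$ such that $j$ is not high and $j+1$ is high. On $[j,j+1]$ we then have $Q<1$ and $Q''\geq(j-1)Q$. Hence $Q(j+\frac12)\leq1/\cosh(\frac12\sqrt{j-1})$. This contradicts the second bound in \eqref{tail} at $x=j+\frac12$.
\end{proof}

\section{Self-similar profiles II}\label{profII}

\begin{proposition}\label{P2}
If $\alpha=2$ and $p\geq6$, then there is an admissible profile.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{P2}]
In view of Lemma \ref{family} (b), we assume for contradiction that
\begin{equation}\label{NB}
\text{no solution }Q_A,\ A>0,\text{ is global and bounded.}
\end{equation}
Let $\mathcal G$ be the set of $A>0$ such that $Q_A$ is global and has no zeros near $+\infty$.

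{\bf Step 1.} {\it If $x_1\geq1$ and $Q_{A_0}$ is global with no zeros in $[x_1,\infty)$, then the same is true of $Q_A$ for all $A$ near $A_0$.}

We may assume $Q_{A_0}>0$ on $[x_1,\infty)$. For even $p$ this follows from Lemma \ref{cont} (c) and \eqref{NB}, and for odd $p$ we can replace the family by $-Q_A$. Let $B$ bound the data at $x_1$ for $A$ near $A_0$. By Lemma \ref{sign} there is $X\geq X_0(x_1,B)$ such that, for $A=A_0$,
\[
Q_A>0\text{ on }[x_1,X],\qquad Q_A'(X)\neq0,\qquad\big(M(X)<0\ \text{ or }\ E(X)>0\big).
\]
These conditions hold for all $A$ in an open interval $J\ni A_0$. By Lemma \ref{cont} (a), for $A\in J$ the solution either is global and positive on $[x_1,\infty)$, or has a first zero $z(A)>X$. Let $J'$ be the set of $A\in J$ of the second kind.

If $z(A)$ were a multiple zero, we would have $E=0$ and $M=Q''\geq0$ there. This is excluded, because $E$ increases and $M$ decreases on $[X,z(A)]$. So $J'$ is open and $z$ is continuous on it.

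By Lemma \ref{pos} (a) and Lemma \ref{trap}, all zeros of $Q_A'$ in $[X,z(A)]$ are simple. None of them is an endpoint. Their number is therefore constant on each component of $J'$.

Suppose $J'\neq\emptyset$. Since $A_0\notin J'$, some component has an endpoint $A_1\in J\setminus J'$. As $A\to A_1$ in this component, $z(A)\to\infty$. It follows that $Q_{A_1}'$ changes sign only finitely many times on $[X,\infty)$. By \eqref{NB}, $Q_{A_1}'\geq0$ near $+\infty$.

By Lemma \ref{pos} (b), $Q_{A_1}$ satisfies the open condition \eqref{T} at some point beyond $X$. Lemma \ref{trap} then shows that $A\notin J'$ for all $A$ near $A_1$, a contradiction. Hence $J'=\emptyset$.

{\bf Step 2.} {\it $\mathcal G=(0,\infty)$.}

The set $\mathcal G$ is open, by Step 1. Fix a large $L$ and let $x_0=-LA^{(p-1)/3}$, $A\geq1$. By \eqref{left}, at $x_0$ we have $Q_A>0$, $Q_A^{p-1}\approx L^{-3}|x_0|$, and $|Q_A'|+|Q_A''|\lesssim Q_A/|x_0|$. Lemma \ref{trap}, with $K=CL^3$, shows that $\mathcal G$ contains all large $A$.

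Let $(A_*,\infty)$ be the unbounded component of $\mathcal G$, and suppose $A_*>0$. Then $Q_{A_*}$ is global, by Lemma \ref{cont}, and it has arbitrarily large zeros. Beyond any of these zeros $E>0$. Choose $X\geq1$ such that
\begin{equation}\label{count}
E(X)>0,\qquad Q_A(X)\neq0
\end{equation}
for $A=A_*$, and hence for $A\in[A_*,A_*+\eta)$. For these $A$, all zeros in $(X,\infty)$ are simple. For $A\in(A_*,A_*+\eta)$ their number is finite, and it is locally constant by Step 1. So it is constant. Since simple zeros persist, $Q_{A_*}$ has only finitely many zeros in $(X,\infty)$, a contradiction.

{\bf Step 3.} {\it Small values of $A$.}

As $x\to+\infty$, the functions $h$, $h'/h$ and $h''/h'$ tend to $+\infty$. The identities \eqref{ME'} hold for $h$ if the terms $Q^p$ and $Q^{p+1}/(p+1)$ are omitted from \eqref{ME}. By Lemma \ref{family} (a) we can thus fix $X\geq p+1$ such that, for all small $A$, the solution $Q=Q_A$ satisfies
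\[
Q''>Q'>Q,\qquad 0<Q<1,\qquad-1<M<0,\qquad0<E<1\qquad\text{at }X .
\]
In particular \eqref{count} holds. As in Step 2,
\begin{equation}\label{const}
\text{the number of zeros of $Q_A$ in $(X,\infty)$ is constant for small $A$.}
\end{equation}

As long as $0<Q\leq1$ and $Q'\geq0$, we have $Q'''\geq Q'$. So $Q''\geq Q'\geq Q$ up to the first point $\tau>X$ where $Q=1$. This point exists, and $\tau\to\infty$ as $A\to0$.

Since $\int_X^\tau Q\leq1$, both $M$ and $E$ are $O(1)$ on $[X,\tau]$. By \eqref{ME}, $Q'\lesssim\sqrt\tau$ there. Hence $E(\tau)\gtrsim\int_X^\tau Q^2\gtrsim\tau^{-1/2}$.

Consider now the interval $[\tau,\tau+1]$, stopping at the first zero of $Q$ if $p$ is even. Let $S$ be the supremum of $|Q|$ on it. Then $|M|\lesssim S$ and $E\lesssim S^2$, so \eqref{ME} gives $S^{p+1}\lesssim\tau S^2$. Thus $|M|\lesssim\tau^{a/2}$. Because $a<1/2$, we have $M^2/x=o(\tau^{-1/2})$. Using $MQ\geq-M^2/x-xQ^2/4$, we obtain
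\[
\frac{Q'^2}2\geq C^{-1}\tau^{-1/2}+\frac{xQ^2}4-\frac{|Q|^{p+1}}{p+1}.
\]
Let $\Theta=(4\tau/3)^{1/(p-1)}$. For large $\tau$ it follows that
\[
Q'^2\gtrsim\tau^{-1/2}+\tau Q^2\ \text{ if }|Q|\leq\Theta,\qquad Q''/Q\leq-\tau/4\ \text{ if }|Q|\geq\Theta .
\]
An interval without zeros therefore consists of at most three pieces. On at most two of them $|Q|\leq\Theta$ and $Q$ is monotone; each has length $O(\tau^{-1/2}\log\tau)$. On the remaining piece $|Q|\geq\Theta$, and its length is $O(\tau^{-1/2})$ by Sturm comparison.

If $p$ is odd, $Q$ thus has at least $C^{-1}\sqrt\tau/\log\tau$ zeros in $[\tau,\tau+1]$. This contradicts \eqref{const}. If $p$ is even, $Q$ has a first zero beyond $\tau$, where $Q'<0$ and $Q''=M<0$. Then \eqref{fall} holds immediately afterwards, so $Q$ is not global. This contradicts Step 2.
\end{proof}

\section{Energy estimates}\label{energy}

From now on $\alpha\in(0,2]$ and $p\geq2$ are arbitrary with $s_c>0$, and $Q$ is an admissible profile. We call $\e$ {\it regular} if $\lambda^{-a}\e(x/\lambda,s)$ is a $C^1$ function of $t$ with values in every $X^k$. Since $\Lambda Q\in H^\infty$, any $H^\infty$ solution of \eqref{eq} gives a regular $\e$ in \eqref{var}. For regular functions, the computations below are justified by returning to the variables $(x,t)$.

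\begin{lemma}\label{en}
Let $k\in\{2,3\}$. There are $\gamma,L>0$ and an inner product $(\cdot,\cdot)_k$ on $X^k$, with an equivalent norm $|\cdot|_k$, such that the following hold.

(a) Regular solutions of $\partial_s\e=\mathcal L\e+F$ satisfy
\[
\frac d{ds}|\e|_k^2\leq-2\gamma|\e|_k^2+C\|\e\|_{L^2(-L,L)}^2+2(F,\e)_k .
\]

(b) If $\e\in X^\infty$ and $|\e|_3\leq1$, then
\[
|\partial_yN(\e)|_2\lesssim|\e|_3^2,\qquad|(\partial_yN(\e),\e)_3|\lesssim|\e|_3^3 .
\]
\end{Lemma>
\end{lemma}

\begin{proof}[Proof of Lemma \ref{en}]
Choose a real $\chi\in C_c^\infty$ equal to $1$ on the set where $(4k+2)|W'|\geq1/2$. Let $\omega_0(y)=\int_{-\infty}^y\chi^2$ and $\omega=1+\delta\omega_0\leq2$, with $\delta>0$ small. Define
\[
|\e|_k^2=\|D^\sigma\e\|_{L^2}^2+\int\omega\,(\partial_y^k\e)^2\,dy .
\]
The forcing contributes $2(F,\e)_k$ in (a), and we omit it from the formulas.

If $B$ is a compact operator from $X^k$ to a Hilbert space, then for every $\eta>0$ there is $L$ such that
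\begin{equation}\label{ehr}
\|B\e\|\leq\eta\|\e\|_{X^k}+L\|\e\|_{L^2(-L,L)} .
\end{equation}
Indeed, unit vectors violating this for $L=1,2,\dots$ would converge weakly to $0$.

We have
\begin{equation}\label{low}
\frac d{ds}\|D^\sigma\e\|_{L^2}^2=-2(\sigma-s_c)\|D^\sigma\e\|_{L^2}^2-2\int D^\sigma\partial_y(W\e)\,D^\sigma\e\,dy .
\end{equation}
The map $\e\mapsto D^\sigma\partial_y(W\e)$ is compact from $X^k$ to $L^2$. For $W\in C_c^\infty$ this is Rellich's theorem. The general case follows by density, since $\|\partial_y(W\e)\|_{H^1}\lesssim\|W\|_{X^2}\|\e\|_{X^2}$.

Next, $f=\partial_y^k\e$ solves
\[
\partial_sf=\partial_yD^\alpha f-(\Lambda+k)f-Wf'-(k+1)W'f-B\e ,
\]
where $B\e=\sum_{j=2}^{k+1}\binom{k+1}jW^{(j)}\partial_y^{k+1-j}\e$. The operator $B:X^k\to L^2$ is compact, because $W'\in H^\infty$. We obtain
\begin{equation}\label{high}
\begin{split}
\frac d{ds}\int\omega f^2={}&-\delta\int f\,[\partial_yD^\alpha,\omega_0]f-2(k-s_c)\int\omega f^2\\
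&+\int\big((y+W)\omega'-(2k+1)\omega W'\big)f^2-2\int\omega f\,B\e .
\end{split}
\end{equation}

The operator $[\partial_yD^\alpha,\omega_0]-(1+\alpha)\chi D^\alpha\chi$ is bounded on $L^2$. To see this, split the symbol $\xi|\xi|^\alpha$ smoothly at $|\xi|\approx1$. For the high-frequency part, the terms of order $\alpha$ and $\alpha-1$ in the symbolic expansion cancel, and the remainder has order $\alpha-2\leq0$. The low-frequency part is Lipschitz, so Schur's test applies, since $\widehat{\omega_0'}\in L^1$.

As $2(k-s_c)\geq3$, for small $\delta$ the right-hand side of \eqref{high} is at most
\[
-\delta\|D^{\alpha/2}(\chi f)\|_{L^2}^2-2\|f\|_{L^2}^2+C\|\chi f\|_{L^2}^2+C\|B\e\|_{L^2}^2 .
\]
Because $\alpha>0$, the sum of the first and third terms is at most $C_\delta\|\chi f\|_{H^{-1}}^2$. The map $\e\mapsto\chi f$ is compact from $X^k$ to $H^{-1}$. Adding \eqref{low} and using \eqref{ehr} proves (a).

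For (b), the first bound follows from \eqref{emb} and the algebra property. It also controls the $\dot H^\sigma$ part of the inner product. Finally,
\[
\partial_y^4N(\e)=G\,\partial_y^4\e+G_1,\qquad G=p(Q+\e)^{p-1}-W ,
\]
with $\|G\|_{W^{1,\infty}}\lesssim|\e|_3$ and $\|G_1\|_{L^2}\lesssim|\e|_3^2$. One integration by parts gives the second bound.
\end{proof}

In the variables $(x,t)$, the equation $\partial_s\e=\mathcal L\e$ is $\partial_tv=\partial_x(D^\alpha v-pU^{p-1}v)$. Its coefficient is real and has bounded derivatives on compact subintervals of $[0,T)$, so it is well-posed in $H^\infty$. By Lemma \ref{en} (a) and density, its solution operators extend to a strongly continuous semigroup $S(s)$ on $X^2$. By the density of $H^\infty$ in every $X^k$, Duhamel's formula holds for regular solutions of \eqref{eps}.

\begin{lemma}\label{split}
There are $\nu\in(0,\gamma/3)$, a finite-rank projection $\Pi$ on $X^2$ commuting with $S(s)$, and a Euclidean norm $|\cdot|$ on $Y=\Pi X^2$, such that
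\[
|S(s)(1-\Pi)\e|_2\leq Ce^{-3\nu s}|\e|_2 .
\]
Moreover $S(s)|_Y=e^{s\mathcal L_0}$, where $\mathcal L_0z\cdot z\geq-\frac\nu2|z|^2$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{split}]
By Lemma \ref{en} (a),
\[
|S(1)\e|_2^2\leq e^{-2\gamma}|\e|_2^2+C\int_0^1\|S(s)\e\|_{L^2(-L,L)}^2\,ds .
\]
The last term tends to $0$ along weakly null sequences. Since $X^2$ is a Hilbert space, the distance from $S(1)$ to the compact operators is at most $e^{-\gamma}<1$. Thus the semigroup is quasi-compact.

For such a semigroup, the spectrum of the generator in the closed right half-plane consists of finitely many isolated eigenvalues of finite algebraic multiplicity, and the semigroup decays exponentially on the complementary spectral subspace \cite[Section V.3]{EN}. Let $\Pi$ be the corresponding spectral projection, which is real. The norm on $Y$ is obtained from a Jordan form with small off-diagonal entries.
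\end{proof}

\section{Proof of Theorem \ref{main}}\label{final}

Part (a) is contained in Propositions \ref{P1} and \ref{P2}. We turn to part (b).

Since $C_c^\infty$ is dense in $X^2$, there is a linear map $\iota:Y\to C_c^\infty$ with $\Pi\iota z=z$. Let $\delta>0$ be small, and choose $\psi\in C_c^\infty$ with $|\psi-Q|_3\leq\delta$. For $z\in Y$ with $|z|\leq\delta$, let
\[
\phi_z=\psi+\iota\big(z-\Pi(\psi-Q)\big)\in C_c^\infty .
\]
Let $\e$ correspond, through \eqref{var}, to the solution of \eqref{eq} with data $\phi_z$. Then $\Pi\e(0)=z$ and $|\e(0)|_3\lesssim\delta$. All constants below are independent of $\delta$.

We claim that, on any interval $[0,s_0]$ on which the solution exists,
\begin{equation}\label{claim}
\sup_{[0,s_0]}e^{\nu s}|\Pi\e(s)|\leq\delta\quad\Longrightarrow\quad\sup_{[0,s_0]}e^{\nu s}|\e(s)|_3\leq C\delta .
\end{equation}
By continuity it suffices to prove this under the additional assumption $|\e(s)|_3\leq\delta^{2/3}e^{-\nu s}$. Duhamel's formula, Lemma \ref{en} (b), and Lemma \ref{split} give
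\[
|(1-\Pi)\e(s)|_2\lesssim\delta e^{-3\nu s}+\delta^{4/3}e^{-2\nu s}.
\]
Hence $\|\e(s)\|_{L^2(-L,L)}\lesssim|\e(s)|_2\lesssim\delta e^{-\nu s}$. Lemma \ref{en}, with $k=3$, now yields
\[
\frac d{ds}|\e|_3^2\leq-\gamma|\e|_3^2+C\delta^2e^{-2\nu s}.
\]
This proves \eqref{claim}, because $\gamma>3\nu$. In particular, by \eqref{emb}, the solution continues to exist as long as $e^{\nu s}|\Pi\e|\leq\delta$.

Suppose that for every $z$ there is a first time $s(z)<\infty$ at which $e^{\nu s}|\Pi\e|=\delta$. We have $\partial_s\Pi\e=\mathcal L_0\Pi\e-\Pi\partial_yN(\e)$. So, at $s=s(z)$,
\[
\frac d{ds}\big(e^{2\nu s}|\Pi\e|^2\big)\geq\nu\delta^2-C\delta^3>0 .
\]
It follows that $s(z)$ is continuous in $z$. Also $s(z)=0$ when $|z|=\delta$. The map $z\mapsto e^{\nu s(z)}\Pi\e(s(z))$ is then a retraction of the ball $|z|\leq\delta$ onto its boundary, which contradicts Brouwer's theorem. (If $Y=\{0\}$, no such time exists in the first place.)

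Thus, for some $z$, the solution exists for all $s\geq0$, that is, for all $t\in[0,T)$, and
\[
|\e(s)|_3\leq C\delta e^{-\nu s}=C\delta\lambda(t)^\nu .
\]
By \eqref{var} and \eqref{emb}, as $t\to T$,
\[
\lambda^a\|u(t)\|_{L^\infty}\to\|Q\|_{L^\infty}>0,\qquad\lambda^{\sigma-s_c}\|D^\sigma u(t)\|_{L^2}\to\|D^\sigma Q\|_{L^2}>0 .
\]
This proves Theorem \ref{main}. \qed

\end{document}
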